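\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\D}{\partial}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Ann}{Ann}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{Qu}{Question}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Proposition C}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Characterizing holonomic singularities by finite data}
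\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The finite determinacy theorem is extended from isolated singularities to singularities that are holonomic in the sense of K.~Saito. We prove that a holonomic hypersurface germ, whose singular locus may have any dimension, is determined up to analytic isomorphism by a finite jet and the Hilbert polynomial of its Tjurina algebra. A corresponding theorem holds for complex space germs of any codimension. In particular, a holonomic free divisor is determined among all free divisors by a finite jet alone. Finally, the deformations of a holonomic germ with flat Tjurina module have a finite dimensional formal moduli space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $D=\{f=0\}$ be a hypersurface germ in $(\C^n,0)$. If its singularity is isolated, then finitely many Taylor coefficients of $f$ determine $D$ up to isomorphism \cite{Sam,Tou,Mat3}, and so does the finite dimensional Tjurina algebra \cite{MY}. These facts underlie the classification of isolated singularities. If the singularity is not isolated, then no jet suffices, because adding general terms of high order makes it isolated. So one may ask: can a non-isolated singularity be recognized from a \emph{finite} amount of algebraic data?

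For the simplest model, the normal crossing divisor, the problem of an effective recognition was taken up by E.~Faber \cite{Fab}. She characterized it as the free divisor with radical Jacobian ideal and smooth normalization, see also \cite{GS}. For general models, the known results use infinite data. Gaffney and Hauser \cite{GH} recover a germ from its whole singular subspace, suitably defined. The determinacy theorems of Siersma \cite{Sie}, Pellikaan \cite{Pel}, Cutkosky--Srinivasan \cite{CS} and M\"ohring--van Straten \cite{MvS} compare two germs whose equations are congruent modulo a fixed ideal, which in general has infinite colength. Thus the two germs must be known in advance to agree along a subspace of positive dimension. The topological determinacy theorem of Fern\'andez de Bobadilla \cite{FdB} is also relative to a fixed ideal.

This article answers the question for all \emph{holonomic} singularities, that is, those on which the logarithmic vector fields have locally finitely many orbits \cite{Sai}. Besides isolated singularities and normal crossings, this class contains hyperplane arrangements, discriminants of reflection groups, and toric, generic determinantal, quotient and symplectic singularities. Only one invariant has to be added to the jet, namely the Hilbert polynomial $P_{\Sing D}$ of the Tjurina algebra $\calo_{\Sing D}=\calo/((f)+J_f)$. Here $\calo=\C\{x_1,\dots,x_n\}$, with maximal ideal $\m$, and $J_f$ is the Jacobian ideal. For large $j$ one has $P_{\Sing D}(j)=\dim \m^j\calo_{\Sing D}/\m^{j+1}\calo_{\Sing D}$.

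For hypersurfaces our result reads as follows.

\begin{thma}[Cor.~\ref{Cor:hyp}]
Let $D=\{f=0\}\subseteq(\C^n,0)$ be a holonomic hypersurface. There is an integer $N$ such that a hypersurface $D'\subseteq(\C^n,0)$ is isomorphic to $D$ if and only if
\[
\calo_{D'}/\m^N\calo_{D'}\cong\calo_D/\m^N\calo_D \qquad\text{and}\qquad P_{\Sing D'}=P_{\Sing D}.
\]
\end{thma}

Nothing further is assumed about $D'$ or about the position of its singular locus. If $D$ has an isolated singularity, the second condition follows from the first, and one recovers the classical theorem. If $\Sing D$ is a curve, the second condition is the equality of two multiplicities. We also obtain a version of the Mather--Yau theorem. All this is deduced from Theorem~\ref{Thm:main}, which holds for complex space germs of any codimension, reduced or not, and under weaker hypotheses than holonomicity.

Among free divisors the Hilbert polynomial can be dropped, and only the general points of the singular locus matter.

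\begin{thmb}[Cor.~\ref{Cor:free}]
Let $D=\{f=0\}$ be a free divisor which, at a general point of each component of $\Sing D$, is the product of a plane curve and a manifold. There is an integer $N$ such that every free divisor with a reduced equation $g\equiv f \bmod \m^N$ is isomorphic to $D$.
\end{thmb}

A second basic property of isolated singularities is that their deformations depend on finitely many parameters. This also carries over.

\begin{thmc}[Prop.~\ref{Prop:def}]
The deformations of a holonomic germ with flat Tjurina module admit a universal formal deformation over a complete Noetherian local $\C$-algebra.
\end{thmc}

For isolated singularities this is the modular stratum of Palamodov \cite{Pal}. Torielli \cite{Tor} constructed formal deformation spaces for certain classes of free divisors. Related finiteness theorems are due to de Jong--van Straten \cite{dJvS} and, for Lagrangian singularities under a condition similar to holonomicity, to Sevenheck--van Straten \cite{SvS}.

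The usual proof of finite determinacy joins $f$ to $g$ by a line segment. This is not possible here, since the segment will in general leave the set of germs with the given Hilbert polynomial. We show instead that $g-f$ is an approximate solution of a system of linear differential equations on the Tjurina algebra. The main step is an estimate which says that approximate solutions of high order are approximately zero, with a \emph{constant} loss of order. It rests on an indicial equation for the Euler operator, an idea borrowed from the theory of $b$-functions. We give no explicit bound for $N$, and we do not prove that the deformation in Proposition~C converges.

In section~\ref{Sec:sing} the general theorem is stated, Theorems A and B are derived from it, and its proof is reduced to the estimate. The estimate is proven in section~\ref{Sec:est}. Section~\ref{Sec:def} treats deformations and ends with some questions.

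\section{Singularities of holonomic spaces}\label{Sec:sing}

All germs are complex analytic, and small representatives are chosen when needed. For a finitely generated $\calo$-module $M$, let $P_M$ be the Hilbert polynomial of $\gr M=\bigoplus_j\m^jM/\m^{j+1}M$. It vanishes if and only if $M$ has finite length. We put $\m^j=\calo$ for $j\le0$. Congruences between vectors, matrices or vector fields are meant coefficientwise. The Artin--Rees lemma and Krull's intersection theorem will be used freely.

Let $f\in\m\calo^r$ be a column vector, let $I=(f)$ be the ideal of its entries, and let $X\subseteq(\C^n,0)$ be the germ defined by $I$. Consider the $\calo$-linear map
\[
\Phi_f:\Der(\calo)\oplus\calo^{r\times r}\longrightarrow\calo^r,\qquad(\theta,A)\longmapsto\theta(f)-Af.
\]
Denote its image by $\mc K_f$. The \emph{Tjurina module} of $f$ is $\mc T_f=\calo^r/\mc K_f$. Let $\rho$ be an $s\times r$ matrix whose rows generate the relations among the entries of $f$, and set
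\[
\mc N=\{h\in\calo^r:\rho h\in I\calo^s\},\qquad T^1_X=\mc N/\mc K_f\subseteq\mc T_f.
\]
This is the usual module of first order deformations of $X$. For a hypersurface $D$ one has $T^1_D=\mc T_f=\calo_{\Sing D}$.

A vector field $\theta$ is \emph{logarithmic} if $\theta(f)=Af$ for some matrix $A$. We then put
\[
\nabla_\theta h=\theta(h)-Ah\qquad(h\in\calo^r).
\]
For every vector field $\xi$ one computes
\[
\nabla_\theta(\xi(f))=[\theta,\xi](f)+\xi(A)f,\qquad
\rho\,\nabla_\theta h=\theta(\rho h)-(\theta(\rho)+\rho A)h.
\]
The rows of $\theta(\rho)+\rho A$ are relations, since $\theta(\rho f)=0$. Hence $\nabla_\theta$ preserves $\mc K_f$ and $\mc N$, and it acts on $\mc T_f$ and on $T^1_X$. On $T^1_X$ it does not depend on the choice of $A$, it is $\calo$-linear in $\theta$, and it satisfies the Leibniz rule
\begin{equation}\label{Equ:leibniz}
\nabla_\theta(ah)=\theta(a)h+a\nabla_\theta h\qquad(a\in\calo).
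\end{equation}
Let $\mc H_X\subseteq T^1_X$ be the vector space of elements killed by all $\nabla_\theta$. The same construction at a nearby point $p$ gives a space $\mc H_{X,p}$.

Fix generators $\theta_1,\dots,\theta_l$ of the module of logarithmic vector fields, and matrices $A_i$ with $\theta_i(f)=A_if$. Write $\nabla_i=\nabla_{\theta_i}$. By coherence the $\theta_i$ are also generators at all nearby points.

\begin{definition}
Let $\Sigma_e$ be the analytic set of all $p\in X$ at which $\theta_1(p),\dots,\theta_l(p)$ span a space of dimension at most $e$. The germ $X$ is called
\begin{enumerate}
\item \emph{holonomic} if $\dim\Sigma_e\le e$ for all $e\ge0$;
\item \emph{generically holonomic} if the zero set $S$ of an associated prime of $T^1_X$ is never contained in $\Sigma_{\dim S-1}$;
\item \emph{of finite type} if $\dim_\C\mc H_{X,p}<\infty$ for all $p\in X$ near $0$.
\end{enumerate}
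\end{definition}

Condition (1) is Saito's, see \cite[\S3]{Sai}. It clearly implies (2), and it implies (3) by Corollary~\ref{Cor:finite} below.

\begin{example}\label{Ex:basic}
(1) Isolated singularities are holonomic. So is every variety on which an algebraic group acts with finitely many orbits, for instance a toric, generic determinantal or Schubert variety. Further examples are hyperplane arrangements, discriminants of finite reflection groups, quotient singularities, and symplectic singularities \cite{Kal}.

(2) The free divisor given by $f=xy(x+y)(x+yz)$, which is discussed in \cite{Fab}, is not holonomic, but it is of finite type. Outside the $z$-axis it has normal crossings. At a point of the axis, the field $\theta=x\D_x+y\D_y$ gives $\nabla_\theta=\theta-4$. Hence $\mc H_{X,p}$ lies in the part of the Tjurina algebra of degree $4$ in $x,y$. This part is the quotient of the binary quartics by $xf_x,yf_x,xf_y,yf_y,f_z$. These five quartics are independent for general $z$, because the cross-ratio varies. So the quotient has finite length.

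(3) Following Whitney, consider for $k\ge2$
\[
f_k=xy(x-y)\bigl(x-(2+z)y\bigr)\bigl(x-(3+z+z^k)y\bigr),
\]
and let $f_\infty$ be obtained by omitting $z^k$. For fixed small $z$, the Milnor algebra of this binary quintic is Gorenstein of length $16$, with socle in degree $6$. The class of $\D_zf_k$ has degree $5$, and it is non-zero since a cross-ratio varies to first order. So it generates an ideal of length $2$. Therefore the Tjurina algebra of $f_k$ is free of rank $14$ over $\C\{z\}$. All $f_k$, $k\le\infty$, thus define free divisors with Hilbert polynomial $14$.

The five tangent planes along the $z$-axis describe a curve germ in the moduli space of five ordered points on a line. Up to permutations of the points, this curve is an analytic invariant. Different values of $k$ give different curves. Hence only finitely many $f_k$ define a germ isomorphic to $\{f_\infty=0\}$, although $f_k\equiv f_\infty\bmod\m^{k+5}$.
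\end{example}

So some hypothesis on the model is needed in Theorems A and B. To treat both theorems at once we use the following term.

\begin{definition}
A finitely generated $\calo$-module $M'$ \emph{matches} $M$ if $P_{M'}=P_M$, or if $M$ and $M'$ are Cohen--Macaulay of the same dimension.
\end{definition}

\begin{theorem}\label{Thm:main}
Let the germ $X$ defined by $f\in\m\calo^r$ be generically holonomic or of finite type. Then there are integers $N>c\ge0$ with the following property. Let $k\ge N$ and $g\equiv f\bmod\m^k$. Suppose that $\calo/(g)$ matches $\calo/(f)$ and that $\mc T_g$ matches $\mc T_f$. Then
\[
f=U\cdot(g\circ\varphi)
\]
for a biholomorphic germ $\varphi\equiv\mathrm{id}\bmod\m^{k-c}$ and a holomorphic matrix $U\equiv1\bmod\m^{k-c}$. In particular, $g$ defines a germ isomorphic to $X$.
\end{theorem}

\begin{remark}
In contrast to the classical theorem, the analogue for formal power series is false in characteristic $p>2$. Take $f=xy(x-y)(x-\lambda y)$ in three variables, with $\lambda\ne0,1$, and let $g$ be obtained by replacing $\lambda$ with $\lambda+z^{p^k}$. Both Tjurina algebras are free of rank $9$ over the power series in $z$. But the cross-ratio is constant for $f$ and not for $g$.
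\end{remark}

\subsection{Special cases of Theorem \ref{Thm:main}}

For hypersurfaces the condition on $\calo/(g)$ holds automatically. We leave aside smooth hypersurfaces, for which Theorems A and B are obvious.

\begin{corollary}\label{Cor:hyp}
Let $D=\{f=0\}\subseteq(\C^n,0)$ be a singular hypersurface that is generically holonomic or of finite type. There is an $N$ such that, for every hypersurface $D'=\{g=0\}\subseteq(\C^n,0)$, the following are equivalent:
\begin{enumerate}
\item $D'\cong D$.
\item $P_{\Sing D'}=P_{\Sing D}$ and $\calo/((g)+\m^N)\cong\calo/((f)+\m^N)$.
\item $P_{\Sing D'}=P_{\Sing D}$ and $\calo/((g)+\m J_g+\m^N)\cong\calo/((f)+\m J_f+\m^N)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $N>\ord f$ as in Theorem~\ref{Thm:main}. All the $\C$-algebras in question have embedding dimension $n$, so isomorphisms between them lift to automorphisms of $\calo$. It follows that (1) implies (2) and (3). It also follows that in (2) and (3) we may assume the two ideals to be equal.

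Assume (2). Then $g\equiv uf\bmod\m^N$ for some $u$, which is a unit because $\ord g=\ord f<N$. Theorem~\ref{Thm:main}, applied to $g/u$, gives (1).

Assume (3). We argue as in \cite{MY,GH}. The contact group acts on $\calo/\m^N$, and the tangent space to the orbit of $f$ is $W=((f)+\m J_f+\m^N)/\m^N$. The tangent space to the orbit of $f+\tau(g-f)$ is contained in $W$ for every $\tau\in\C$. It equals $W$ for $\tau$ in a cofinite set containing $0$ and $1$. This set is connected and $g-f\in W$. By Mather's lemma \cite[Lemma 3.1]{Mat4}, the classes of $f$ and $g$ lie in one orbit. This gives (2).
\end{proof}

By a theorem of Aleksandrov \cite{Ale}, a singular reduced hypersurface $D\subseteq(\C^n,0)$ is free if and only if $\calo_{\Sing D}$ is Cohen--Macaulay of dimension $n-2$.

\begin{corollary}\label{Cor:free}
Let $D=\{f=0\}$ be a singular free divisor. Assume that $D$ is of finite type, or that $D$ is the product of a plane curve and a manifold at a general point of each component of $\Sing D$. Then there is an $N$ such that every free divisor with a reduced equation $g\equiv f\bmod\m^N$ is isomorphic to $D$.
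\end{corollary}

\begin{proof}
Since $T^1_D=\calo_{\Sing D}$ is Cohen--Macaulay, its associated primes correspond to the components of $\Sing D$, which have dimension $n-2$. At a point where $D$ is a product as stated, there are $n-2$ linearly independent logarithmic vector fields. So the second hypothesis makes $D$ generically holonomic. For $N\ge2$ the divisor $\{g=0\}$ is singular, hence $\mc T_g$ is Cohen--Macaulay of dimension $n-2$ and matches $\mc T_f$. Now apply Theorem~\ref{Thm:main}.
\end{proof}

For example, a free divisor that agrees to sufficiently high order with the discriminant of a finite reflection group is isomorphic to that discriminant.

\subsection{General proof of Theorem \ref{Thm:main}}

There are three steps.
\begin{itemize}
\item[(i)] The matching conditions force the relations and the logarithmic vector fields of $f$ to persist for $g$, after small corrections.
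\item[(ii)] Consequently $g-f$ is close to $\mc N$ and is almost killed by the $\nabla_i$. By the estimate of section~\ref{Sec:est}, it is then close to $\mc K_f$.
\item[(iii)] A coordinate change now raises the order of $g-f$, and the process can be repeated.
\end{itemize}

We will use the following standard fact twice. Let $M\ne0$ be a finitely generated $\calo$-module of dimension $d$. After a general linear change of coordinates, $t=(x_1,\dots,x_d)$ is a system of parameters for $\gr M$. Then $M$ is finite over $\C\{t\}$, and by Nakayama's lemma there is a $c_0$ such that
\begin{equation}\label{Equ:reduction}
\m^{j+c_0}M\subseteq(t)^jM\subseteq\m^jM\qquad\text{for all }j\ge0.
\end{equation}

Step (i) is the next lemma. It is in the spirit of the work of Eisenbud \cite{Eis} and Srinivas--Trivedi \cite{ST} on small perturbations.

\begin{lemma}\label{Lem:lift}
Let $\Phi:\calo^a\to\calo^b$ be a linear map. There is an integer $c$ with the following property. If $k>c$, if $\Phi'\equiv\Phi\bmod\m^k$, and if $\coker\Phi'$ matches $\coker\Phi$, then every $\sigma\in\ker\Phi$ is congruent modulo $\m^{k-c}$ to an element of $\ker\Phi'$.
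\end{lemma}

\begin{proof}
Denote the images by $K,K'$ and the cokernels by $M,M'$. Since $\Phi'\sigma=(\Phi'-\Phi)\sigma$ lies in $K'\cap\m^k\calo^b$, it suffices to prove
\begin{equation}\label{Equ:AR}
K'\cap\m^k\calo^b\subseteq\m^{k-c}K'.
\end{equation}
We find a constant for each of the two kinds of matching and take the larger one.

\emph{Case $P_{M'}=P_M$.} Choose finitely many $v_i\in\calo^a$ such that the initial forms of the $\Phi v_i$ generate the module $\ini(K)$ of initial forms of $K$. Let $c$ bound the orders of the $\Phi v_i$, and also the degrees occurring in the largest finite length submodule of $\gr M$. For $k>c$ the vectors $\Phi'v_i$ and $\Phi v_i$ have the same initial form. Hence $\ini(K)\subseteq\ini(K')$.

The submodule $\ini(K')/\ini(K)$ of $\gr M$ has Hilbert polynomial $P_M-P_{M'}=0$, so it has finite length. It vanishes in degrees less than $k$, because $K+\m^k\calo^b=K'+\m^k\calo^b$. By the choice of $c$ it is zero. Thus the initial forms of the $\Phi'v_i$ generate $\ini(K')$. Cancelling initial forms successively gives
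\[
K'\cap\m^k\calo^b\subseteq\m^{k-c}K'+\m^j\calo^b\qquad\text{for all }j,
\]
and \eqref{Equ:AR} follows from Krull's theorem.

\emph{Case $M,M'$ Cohen--Macaulay of dimension $d$.} Choose $t$ and $c_0$ as in \eqref{Equ:reduction}. Then $M$ is free over $\C\{t\}$. Let $b_1,\dots,b_q\in\calo^b$ represent a basis. If $k>c_0+1$, Nakayama's lemma gives $K+(t)\calo^b=K'+(t)\calo^b$. So $t$ is a system of parameters for $M'$, and $M'$ is free over $\C\{t\}$ with the same basis.

By \eqref{Equ:reduction} and Artin--Rees there is a $c>c_0$ such that each $w\in\m^j\calo^b$ can be written as
\[
w=\sum a_i(t)b_i+\Phi v,\qquad v\in\m^{j-c}\calo^a.
\]
Replacing $\Phi v$ by $\Phi'v$ produces an error of order at least $j-c+k>j$, to which we apply the same procedure. So each $w\in\m^k\calo^b$ has expressions
\[
w=\sum a_i(t)b_i+\Phi'v+w',\qquad v\in\m^{k-c}\calo^a,
\]
with $w'$ of arbitrarily high order. If $w\in K'$, then $\sum a_ib_i=-w'$ in $M'$. As $M'$ is free on the $b_i$, the orders of the $a_i$ tend to infinity with the order of $w'$. Again \eqref{Equ:AR} follows from Krull's theorem.
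\end{proof}

Step (ii) rests on the following estimate, which is proven in the next section.

\begin{proposition}\label{Prop:estimate}
Let $X$ be generically holonomic or of finite type, and put $T=T^1_X$. There are integers $N_0,C\ge0$ such that for all $j$
\begin{equation}\label{Equ:est}
h\in\m^{N_0}T\ \text{ and }\ \nabla_1h,\dots,\nabla_lh\in\m^jT\quad\Longrightarrow\quad h\in\m^{j-C}T.
\end{equation}
\end{proposition}

We need it in terms of vectors in $\calo^r$.

\begin{lemma}\label{Lem:vector}
Under the same hypothesis there are integers $N_1,c_1\ge0$ with the following property. If $h\in\m^{N_1}\calo^r$ satisfies
\[
\rho h\in I\calo^s+\m^j\calo^s\qquad\text{and}\qquad\nabla_ih\in\mc K_f+\m^j\calo^r\quad(1\le i\le l),
\]
then $h\in\mc K_f+\m^{j-c_1}\calo^r$.
\end{lemma}

\begin{proof}
Let $a$ be an Artin--Rees constant both for the image of $\rho:\calo^r\to(\calo/I)^s$ and for $T\subseteq\mc T_f$. Put $N_1=N_0+a$ and $c_1=2a+1+C$. We may assume $j-c_1>N_1$, since otherwise there is nothing to prove.

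The first condition gives $h=h'+h''$ with $h'\in\mc N$ and $h''\in\m^{j-a}\calo^r$. The class $[h']$ lies in $T\cap\m^{N_1}\mc T_f\subseteq\m^{N_0}T$. Since $\nabla_i$ lowers orders by at most one,
\[
\nabla_i[h']\in T\cap\m^{j-a-1}\mc T_f\subseteq\m^{j-2a-1}T.
\]
By \eqref{Equ:est} we get $[h']\in\m^{j-c_1}T$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Put $\mu=c_1+2$. Call a vector $g\in\calo^r$ \emph{admissible} if there are $\rho'\equiv\rho$, $\theta_i'\equiv\theta_i$ and $A_i'\equiv A_i$ modulo $\m^\mu$ such that
\[
\rho'g=0\qquad\text{and}\qquad\theta_i'(g)=A_i'g\quad(1\le i\le l).
\]
Apply Lemma~\ref{Lem:lift} to the map $\calo^r\to\calo$ given by $f$, and to $\Phi_f$, noting that $\Phi_g\equiv\Phi_f\bmod\m^{k-1}$. It shows that the vector $g$ of the theorem is admissible once $N$ is large enough. From now on only admissibility is used.

Let $c$ be an Artin--Rees constant for $\mc K_f\subseteq\calo^r$, and enlarge $N$ so that
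\[
N\ge\max(N_1,\ 2c+2,\ \mu+c+1).
\]

\emph{Claim.} Let $g$ be admissible, with $g\equiv f\bmod\m^k$ and $k\ge N$. Then there are $\varphi\equiv\mathrm{id}$ and $U\equiv1$ modulo $\m^{k-c}$ such that $g_1=U\cdot(g\circ\varphi)$ is admissible and $g_1\equiv f\bmod\m^{k+1}$.

Write $g=f+h$. Since $\rho f=0$ and $\theta_i(f)=A_if$, we have
\begin{align*}
\rho h&=(\rho-\rho')(f+h)\ \in\ I\calo^s+\m^{k+\mu}\calo^s,\\
\nabla_ih&=(\theta_i-\theta_i')(f+h)-(A_i-A_i')(f+h)\ \in\ \mc K_f+\m^{k+\mu-1}\calo^r.
\end{align*}
Lemma~\ref{Lem:vector}, with $j=k+\mu-1$, shows that $h$ is congruent modulo $\m^{k+1}$ to an element of $\mc K_f$. This element lies in $\mc K_f\cap\m^k\calo^r\subseteq\m^{k-c}\mc K_f$. Hence
\[
h\equiv\xi(f)+Bf\mod\m^{k+1},
\]
where the vector field $\xi$ and the matrix $B$ have coefficients in $\m^{k-c}$. Put $\varphi(x)=x-\xi(x)$ and $U=1-B$. Since $2(k-c)>k$ and $2k-c-1>k$, Taylor's formula gives
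\[
g_1\equiv f+h-\xi(f)-Bf\equiv f\mod\m^{k+1}.
\]
To see that $g_1$ is admissible, put
\[
\rho''=\varphi^*(\rho')U^{-1},\qquad\theta_i''=\varphi^*\circ\theta_i'\circ(\varphi^*)^{-1},\qquad
A_i''=\bigl(\theta_i''(U)+U\varphi^*(A_i')\bigr)U^{-1}.
\]
Then $\rho''g_1=0$ and $\theta_i''(g_1)=A_i''g_1$. These data are congruent to $\rho',\theta_i',A_i'$ modulo $\m^{k-c-1}$, and $k-c-1\ge\mu$. This proves the claim.

Apply the claim successively for $k,k+1,k+2,\dots$. The composed transformations converge in the $\m$-adic topology. Their limit is a formal solution $(\hat U,\hat\varphi)$ of the analytic equations
\[
U\cdot g(y)=f(x)
\]
in the unknowns $(U,y)$, and it is congruent to $(1,x)$ modulo $\m^{k-c}$. By Artin's approximation theorem \cite{Art}, a formal solution of analytic equations agrees to any prescribed order with a convergent one. This yields $U$ and $\varphi$.
\end{proof}

\section{Holonomic singularities and logarithmic vector fields}\label{Sec:est}

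Here we prove Proposition~\ref{Prop:estimate}. By a \emph{$\nabla$-module} we mean a finitely generated $\calo$-module with $\C$-linear operators $\nabla_1,\dots,\nabla_l$ that satisfy \eqref{Equ:leibniz} for $\theta_1,\dots,\theta_l$. We say that it \emph{satisfies the estimate} if \eqref{Equ:est} holds for it with some constants $N_0,C$. We will cut $T^1_X$ into pieces of pure dimension and derive an ordinary differential equation on each piece.

\begin{lemma}\label{Lem:extension}
Let $0\to M'\to M\to M''\to0$ be an exact sequence of $\nabla$-modules. If $M'$ and $M''$ satisfy the estimate, then so does $M$.
\end{lemma}

\begin{proof}
Let $N_0',C'$ and $N_0'',C''$ be the constants for $M'$ and $M''$, and let $a$ be an Artin--Rees constant for $M'\subseteq M$. Put $N_0=\max(N_0'+a,N_0'')$ and $C=C'+C''+a+1$. Let $h\in\m^{N_0}M$ with all $\nabla_ih\in\m^jM$. We may assume $j-C''\ge N_0$.

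By the estimate for $M''$ we can write $h=h'+h_1$ with $h'\in M'$ and $h_1\in\m^{j-C''}M$. Then
\[
h'\in M'\cap\m^{N_0}M\subseteq\m^{N_0'}M',\qquad
\nabla_ih'\in M'\cap\m^{j-C''-1}M\subseteq\m^{j-C''-1-a}M'.
\]
The estimate for $M'$ gives $h'\in\m^{j-C}M'$, so $h\in\m^{j-C}M$.
\end{proof}

Let $T_e$ be the largest submodule of $T=T^1_X$ of dimension at most $e$. If an ideal $\mathfrak a$ kills $h$, then $\mathfrak a^2$ kills $\nabla_ih$, by \eqref{Equ:leibniz}. So the $T_e$ are $\nabla$-modules. The associated primes of $T_e/T_{e-1}$ are the associated primes of $T$ of dimension $e$.

Fix $e\ge1$ with $M=T_e/T_{e-1}\ne0$. Choose $t=(t_1,\dots,t_e)$ as in \eqref{Equ:reduction}. Put $\Lambda=\C\{t\}$, let $L$ be its field of fractions, and write $\D_\nu=\D/\D t_\nu$. Since all associated primes of $M$ have dimension $e$, the finite $\Lambda$-module $M$ is torsion free. Choose a basis $b_1,\dots,b_q$ of $L\otimes_\Lambda M$ such that
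\[
M\subseteq\Lambda b_1\oplus\dots\oplus\Lambda b_q=\Lambda^q.
\]
For $a\in\Lambda$ one has $\theta_i(a)=\sum_\nu\theta_i(t_\nu)\D_\nu a$. By the Leibniz rule, $\nabla_i$ therefore extends to $L\otimes_\Lambda M=L^q$, where it takes the form
\begin{equation}\label{Equ:system}
\nabla_i=\sum_{\nu=1}^e\Theta_{i\nu}\D_\nu+\Gamma_i.
\end{equation}
Here $\Theta_{i\nu}$ and $\Gamma_i$ are $q\times q$ matrices over $L$, and $\Theta_{i\nu}$ is the matrix of multiplication by $\theta_i(t_\nu)\in\calo$.

Let $\mc D=L\langle\D_1,\dots,\D_e\rangle$ be the ring of differential operators over $L$. Elements of $\mc D^q$ are regarded as rows acting on the columns $L^q$. Let $\mc L\subseteq\mc D^q$ be the left submodule generated by the rows of the operators \eqref{Equ:system}, and let $\varepsilon_1,\dots,\varepsilon_q$ be the standard basis of $\mc D^q$.

For germs of finite type, and only for these, we need the linear case of the existence theorem of Riquier and Janet, see \cite{Riq} or \cite[Ch.~VIII]{Rit}. The parametric derivatives of that theory form an $L$-basis of $\mc D^q/\mc L$.

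\begin{theorem}[Riquier--Janet]\label{Thm:Riquier}
Let $\mc L\subseteq\mc D^q$ be generated by finitely many given rows. If $\dim_L\mc D^q/\mc L=\infty$, then at every point of $\C^e$ near $0$ and outside some hypersurface, the corresponding system of linear differential equations has an infinite dimensional space of holomorphic solution germs.
\end{theorem}

\begin{lemma}\label{Lem:rank}
If $X$ is generically holonomic or of finite type, then $\dim_L\mc D^q/\mc L<\infty$.
\end{lemma}

\begin{proof}
Suppose first that $X$ is generically holonomic. By \eqref{Equ:leibniz} the ideal $\Ann M$ is stable under the $\theta_i$. Hence so are its minimal primes, by Seidenberg's theorem \cite{Sei}. Thus the $\theta_i$ are tangent to each component $S$ of the support of $M$. By hypothesis they span the tangent space of $S$ at a general point, and at such a point $t$ is a coordinate system on $S$. So the matrix $(\theta_i(t_\nu))$ has rank $e$ over each residue field of the Artinian ring $R=L\otimes_\Lambda(\calo/\Ann M)$.

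It follows that there are $\beta_{\nu i}\in R$ with $\sum_i\beta_{\nu i}\theta_i(t_{\nu'})=\delta_{\nu\nu'}$. The $\beta_{\nu i}$ act on $L^q$ by matrices, and \eqref{Equ:system} gives
\[
\sum_i\beta_{\nu i}\nabla_i=\D_\nu+\Gamma_\nu'
\]
with a matrix $\Gamma_\nu'$ over $L$. So the $L$-span of $\varepsilon_1,\dots,\varepsilon_q$ in $\mc D^q/\mc L$ is stable under all $\D_\nu$, and is therefore the whole module.

Now suppose that $X$ is of finite type. Extend $T_{e-1}\subseteq T_e\subseteq T$ and $M$ to coherent sheaves near $0$, in such a way that $t$ is a finite map on the support of $M$. The direct image $t_*M$ has stalk $\bigoplus_{t(p)=\tau}M_p$ at $\tau\in\C^e$. For $\tau$ outside a hypersurface, this stalk is free with basis $b_1,\dots,b_q$, the operators on it are given by \eqref{Equ:system}, and none of the points $p$ in question lies in the support of $T_{e-1}$. Then $M_p=(T_e)_p\subseteq T^1_{X,p}$. So the solutions of the system at $\tau$ form a subspace of the finite sum $\bigoplus_p\mc H_{X,p}$, which is finite dimensional. The assertion follows from Theorem~\ref{Thm:Riquier}.
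\end{proof}

\begin{lemma}\label{Lem:euler}
If $\dim_L\mc D^q/\mc L<\infty$, then $M$ satisfies the estimate.
\end{lemma}

\begin{proof}
Let $E=\sum_\nu t_\nu\D_\nu$ be the Euler operator, and fix an index $\kappa\in\{1,\dots,q\}$. The classes of $\varepsilon_\kappa,E\varepsilon_\kappa,E^2\varepsilon_\kappa,\dots$ in $\mc D^q/\mc L$ are linearly dependent over $L$. Hence there are elements $a_0,\dots,a_d\in L$, not all zero, and rows $Q_1,\dots,Q_l\in\mc D^q$ such that
\begin{equation}\label{Equ:ode}
\sum_{\lambda=0}^da_\lambda E^\lambda u_\kappa=\sum_{i=1}^lQ_i(\nabla_iu)\qquad\text{for all }u=(u_1,\dots,u_q)^T\in L^q.
\end{equation}
After multiplying on the left by a common denominator, the $a_\lambda$ and the coefficients of the $Q_i$ lie in $\Lambda$. Let $w$ bound the orders of the differential operators $Q_i$. Put $\alpha=\min_\lambda\ord a_\lambda$, and let $\bar a_\lambda$ be the homogeneous part of degree $\alpha$ of $a_\lambda$.

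Let $v\in\Lambda$ have order $m$ and initial form $\bar v$. Since $E\bar v=m\bar v$,
\[
\sum_\lambda a_\lambda E^\lambda v=\Bigl(\sum_\lambda m^\lambda\bar a_\lambda\Bigr)\bar v+\text{terms of degree}>m+\alpha.
\]
The expression in parentheses is a non-zero polynomial in $m$ with coefficients in $\C[t]$. So it does not vanish once $m$ is at least some $m_0$. For such $m$ the left hand side has order exactly $m+\alpha$.

Now let $u\in(t)^{m_0}\Lambda^q$ with all $\nabla_iu\in(t)^j\Lambda^q$. The right hand side of \eqref{Equ:ode} has order at least $j-w$. Therefore $\ord u_\kappa\ge j-w-\alpha$. Taking the maximum of the constants over all $\kappa$, we obtain the estimate for the filtration $M\cap(t)^j\Lambda^q$ of $M$. By Artin--Rees and \eqref{Equ:reduction}, this filtration differs from the $\m$-adic one by a bounded shift. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{Prop:estimate}]
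The module $T_0$ has finite length, so it satisfies the estimate for any $N_0$ with $\m^{N_0}T_0=0$. For $e\ge1$ the modules $T_e/T_{e-1}$ satisfy it by Lemmas~\ref{Lem:rank} and~\ref{Lem:euler}. By Lemma~\ref{Lem:extension} and induction on $e$, so does $T=T_n$.
\end{proof}

\begin{corollary}\label{Cor:finite}
If $X$ is generically holonomic, then $\mc H_X$ is finite dimensional. Every holonomic germ is of finite type.
\end{corollary}

\begin{proof}
By \eqref{Equ:est} and Krull's theorem, $\mc H_X\cap\m^{N_0}T=0$. So $\mc H_X$ embeds into $T/\m^{N_0}T$. A small representative of a holonomic germ is holonomic at each of its points, which gives the second assertion.
\end{proof}

\section{Holonomic singularities and equisingular deformations}\label{Sec:def}

In this section we interpret $\mc H_X$ as a tangent space. This explains why it plays the role that $T^1_X$ plays for isolated singularities.

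Let $B$ be a local Artinian $\C$-algebra with residue field $\C$. A deformation of $X$ over $B$ is given by a lifting $F\in(\calo\otimes B)^r$ of $f$ such that $R_F=(\calo\otimes B)/(F)$ is flat over $B$. Its Tjurina module $\mc T_F=\coker\Phi_F$ is formed with the $B$-linear derivations. It commutes with base change and fits into an exact sequence
\begin{equation}\label{Equ:der}
0\longrightarrow\Der_B(R_F)\longrightarrow R_F^n\xrightarrow{\ \D_xF\ }R_F^r\longrightarrow\mc T_F\longrightarrow0.
\end{equation}

\begin{definition}
The deformation is called \emph{equisingular} if $\mc T_F$ is flat over $B$.
\end{definition}

The equations of isomorphic deformations differ by a $B$-linear coordinate change and an invertible matrix. So equisingularity depends only on the isomorphism class, and it defines a subfunctor $\mathrm{ES}_X$ of the deformation functor $\mathrm{Def}_X$.

\begin{proposition}\label{Prop:def}
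The tangent space of $\mathrm{ES}_X$ is $\mc H_X$. The functor $\mathrm{ES}_X$ is pro-represented by a complete Noetherian local $\C$-algebra if and only if $\dim_\C\mc H_X<\infty$. In particular this holds for every generically holonomic germ.
\end{proposition}

\begin{proof}
Let $F=f+\epsilon h$ with $h\in\mc N$ and $\epsilon^2=0$. Then $\Phi_F=\Phi_f+\epsilon\Phi_h$. Its cokernel is flat over $\C[\epsilon]$ if and only if every $(\theta,A)\in\ker\Phi_f$ lifts to $\ker\Phi_F$. This means $\Phi_h(\theta,A)=\nabla_\theta h\in\mc K_f$. So the tangent space is $\mc H_X$, and its finite dimensionality is necessary.

For the converse we check Schlessinger's conditions \cite[Thm.~2.11]{Sch}, as one does for the modular stratum of an isolated singularity. Condition (H3) is the hypothesis. Conditions (H1) and (H2) hold for $\mathrm{Def}_X$. They pass to $\mathrm{ES}_X$ once we know that a deformation $F$ over $\tilde B=B'\times_BB''$ is equisingular whenever its restrictions to $B'$ and $B''$ are.

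To see this, choose a free $\tilde B$-module $G$ and a map $G\to\mc T_F$ that is bijective modulo the maximal ideal. The map is surjective, since that ideal is nilpotent. By flatness it becomes bijective over $B'$ and over $B''$. As $G$ embeds into $(G\otimes B')\times(G\otimes B'')$, the map is also injective. So $\mc T_F$ is flat.

For (H4) it suffices to show that automorphisms of equisingular deformations lift along surjections $B'\to B$. Indeed, isomorphisms over the two factors of a fibre product can then be adjusted to agree over $B$, and glued. Let $F'$ be equisingular over $B'$, with restriction $F$ over $B$. All terms of the sequence \eqref{Equ:der} for $F'$ are flat over $B'$, so it stays exact under base change. Hence $\Der_{B'}(R_{F'})\to\Der_B(R_F)$ is surjective. An automorphism of $R_F$ over $B$ that induces the identity on $X$ has the form $\exp\delta$, for a derivation $\delta$ that vanishes modulo the maximal ideal of $B$. If $\delta'$ is a lifting of $\delta$, then $\exp\delta'$ is the required lifting.

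The last assertion follows from Corollary~\ref{Cor:finite}.
\end{proof}

Thus $X$ is of finite type exactly when each of its germs has a finite dimensional formal moduli space of equisingular deformations. By Theorem~\ref{Thm:main}, this infinitesimal condition already implies finite determinacy. Three points remain open.

\begin{Qu}
Does the conclusion of Theorem~\ref{Thm:main} hold if $\mc H_{X,p}$ is assumed to be finite dimensional only for $p=0$?
\end{Qu}

\begin{Qu}
For a holonomic hypersurface given by a polynomial, how fast does the smallest $N$ in Theorem~A grow with the degree and the number of variables?
\end{Qu}

\begin{Qu}
Is the universal equisingular deformation of a holonomic germ convergent?
\end{Qu}

\end{document}
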